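# The Kazhdan–Lusztig category of a simple affine vertex algebra at every rational level above the critical level

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathfrak g$ be a simple Lie algebra and let $k+h^\vee\in\mathbb Q_{>0}$. We prove that $\mathrm{KL}_k(\mathfrak g)$ is ribbon equivalent to the semisimplification of the category of tilting modules at level $-k-2h^\vee$, with the braiding reversed. The level need not be admissible. For $\mathfrak g=\mathfrak{sl}_N$ we obtain closed formulas for the simple objects and the fusion rules at every such level.

## 1. Introduction

Throughout, $\mathfrak g$ is a complex simple Lie algebra and $\kappa=k+h^\vee\in\mathbb Q_{>0}$. We write $V^k(\mathfrak g)$ and $L_k(\mathfrak g)$ for the universal and the simple affine vertex algebra. For a dominant integral weight $\lambda$, let $L_k(\lambda)$ be the simple level $k$ module whose top has highest weight $\lambda$. The category $\mathrm{KL}_k(\mathfrak g)$ consists of the ordinary $L_k(\mathfrak g)$-modules of finite length.

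### Previous results

Adamović, Creutzig, Perše and Vukorepa [ACPV] treated $\mathfrak{sl}_m$ at the non-admissible level $k=-\frac{m+1}2$ for even $m\ge4$. They showed that $\mathrm{KL}_k$ is a semisimple rigid braided tensor category whose simple objects are the simple currents $L_k(i\omega_1)$ and $L_k(i\omega_{m-1})$. Other particular non-admissible levels are treated in [AP, AKMPP, CY, ALY]. The strongest general results I know are the following.

* At **admissible** levels, Liu and Wang [LW] identify $\mathrm{KL}_k(\mathfrak g)$ with the semisimplified tilting category of a quantum group, extending Finkelberg's theorem. Outside types ADE they assume the Kazhdan–Lusztig equivalence at the dual level.
* McRae [M] proves rigidity for $k+h^\vee\notin\mathbb Q_{\ge0}$. He also **announces** that $\mathrm{KL}_k(\mathfrak g)$ is rigid and semisimple for all $\kappa\in\mathbb Q_{>0}$. The announcement does not describe the simple objects or identify the category.
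* For $\mathfrak{sl}_2$, McRae and Yang [MY] identify the projective objects in the Kazhdan–Lusztig category of $V^k(\mathfrak{sl}_2)$ with tilting modules, monoidally.

### Results

Let $\mathcal T$ be the ribbon category of tilting modules for $\hat{\mathfrak g}$ at the dual level $-k-2h^\vee$ (see §2), with indecomposable objects $T(\lambda)$. Let $\overline{\mathcal T}$ be its semisimplification. The superscript "rev" means that the braiding and the twist are inverted.

**Theorem A.** The projective objects among the $C_1$-cofinite grading-restricted generalized $V^k(\mathfrak g)$-modules form a ribbon category $\mathcal P$. There is a ribbon equivalence $\mathcal T^{\rm rev}\simeq\mathcal P$ sending $T(\lambda)$ to the projective cover of $L_k(\lambda)$.

**Theorem B.** The module $L_k(\lambda)$ is an $L_k(\mathfrak g)$-module if and only if the categorical dimension of $T(\lambda)$ is nonzero. Every ordinary $L_k(\mathfrak g)$-module is a direct sum of such modules. There is a ribbon equivalence
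$$\overline{\mathcal T}^{\,\rm rev}\simeq \mathrm{KL}_k(\mathfrak g),\qquad T(\lambda)\mapsto L_k(\lambda).$$

These theorems hold for all $\mathfrak g$ and all $\kappa\in\mathbb Q_{>0}$. Wherever the Kazhdan–Lusztig equivalence holds at the dual level, $\mathcal T^{\rm rev}$ is the tilting category of Lusztig's quantum group at $\zeta=e^{\pi i/\kappa}$. For $\mathfrak{sl}_N$ that equivalence holds for every $\kappa$ [KL, Theorem 38.1], and Theorem B becomes explicit.

Write $k+N=p/q$ in lowest terms, and $N=ap+b$ with $0\le b<p$. Consider pairs $(y,\mu)\in\mathbb Z^a\times\mathbb Z^b$ of weakly decreasing sequences, with $\mu_1-\mu_b\le p-b$ if $b>0$. Let $\lambda(y,\mu)\in\mathbb Z^N$ be the decreasing rearrangement of $p$ copies of $y$ and one copy of $\mu$. View it as an $\mathfrak{sl}_N$-weight and put $L(y,\mu)=L_k(\lambda(y,\mu))$.

**Theorem C.** The simple objects of $\mathrm{KL}_k(\mathfrak{sl}_N)$ are exactly the $L(y,\mu)$. Two pairs give the same module exactly when they differ by adding one integer to all $a+b$ entries. The fusion rules are
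$$L(y,\mu)\boxtimes L(z,\nu)\cong\bigoplus_{x,\pi}c_{yz}^{x}\,N_{\mu\nu}^{\pi}\;L(x,\pi).$$
Here $c_{yz}^x$ is the tensor product multiplicity for $GL_a$. The number $N_{\mu\nu}^\pi$ is the level $p-b$ fusion coefficient of $\mathfrak{sl}_b$ if $|\pi|=|\mu|+|\nu|$ (read as $1$ when $b\le1$), and is $0$ otherwise.

The case $a=b=1$, $q=2$ is the main theorem of [ACPV]. The case $a=2$, $b=1$, $q=1$ settles the odd values of $m$ left open there.

**Corollary D.** Let $m=2p+1\ge5$ and $k=-\frac{m+1}2$. The fusion ring of $\mathrm{KL}_k(\mathfrak{sl}_m)$, with its basis of simple objects, is the representation ring of $GL_2$. The simple objects have highest weights
$$r\omega_1+s\omega_{p+1},\qquad r\omega_p+s\omega_{p+1},\qquad r\omega_p+s\omega_{2p}\qquad(r,s\in\mathbb Z_{\ge0}).$$
The simple currents are exactly the $L_k(i\omega_1)$ and $L_k(i\omega_{m-1})$.

To deduce this, normalize $\mu=0$ and consider the three possible positions of $0$ relative to $y_1\ge y_2$.

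**What is new.** To my knowledge, the following are new:

* Theorem A in rank greater than one;
* the classification and the equivalence in Theorem B at general non-admissible levels;
* Theorem C for $p<N$, outside special families such as those above.

The proof also gives the semisimplicity and rigidity announced by McRae, without using that announcement. I claim no priority for those two statements.

**Method and credit.** We realize the Arkhipov–Soergel duality [S] between the two levels by chiral differential operators, in the spirit of [AG, Z]. The main step (§4) shows that their vertex algebra structure makes this duality monoidal. This is a non-semisimple analogue of the braid-reversing equivalences of [CKM]. The idea of comparing opposite levels goes back to Finkelberg. The link between tensor ideals and subobjects of the unit used in §5 is an idea of Coulembier [C]. Section 6 adapts the argument of [BEEO] from characteristic $p$ to quantum groups.

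## 2. Preliminaries

Put $k^\pm=-h^\vee\pm\kappa$, $V^\pm=V^{k^\pm}(\mathfrak g)$ and $\mathfrak n=t^{-1}\mathfrak g[t^{-1}]$. Let $\mathcal O^\pm$ be the category of level $k^\pm$ modules in which each vector generates a finite-dimensional $\mathfrak g[t]$-module on which $t\mathfrak g[t]$ acts nilpotently. It contains all ordinary modules. Its finitely generated objects form the category $\mathcal C^\pm$ of $C_1$-cofinite grading-restricted generalized $V^\pm$-modules.

For a module $M$, let $M_{[\alpha]}$ be its generalized $L_0$-eigenspaces and $M'$ its contragredient. Put
$$\overline M=\prod_\alpha M_{[\alpha]},\qquad Z(M)=M/\mathfrak nM.$$
For $M\in\mathcal C^\pm$ the space $Z(M)$ is graded and finite-dimensional, so the projection extends to $\overline M\to Z(M)$.

Let $\Delta^\pm(E)=U(\mathfrak n)\otimes E$ be the Weyl module induced from a finite-dimensional $\mathfrak g$-module $E$. The lowest conformal weight of $\Delta^\pm(\lambda)$ is $\pm h_\lambda$, where $h_\lambda=(\lambda,\lambda+2\rho)/2\kappa$. We have $h_\lambda>0$ for $\lambda\neq0$, and only finitely many $\lambda$ have $h_\lambda$ below a given bound.

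Every object of $\mathcal C^\pm$ has a finite filtration by quotients of Weyl modules. It is *$\Delta$-filtered* if it has a finite filtration by Weyl modules. It is then free over $U(\mathfrak n)$.

We use the following known results.

**(T) Tensor products** [HLZ, H]. The category $\mathcal C^\pm$ is braided monoidal with twist $e^{2\pi iL_0}$. The product $M\boxtimes N$ carries a universal $P(1)$-intertwining map
$$M\otimes N\to\overline{M\boxtimes N},\qquad m\otimes n\mapsto m\boxtimes n.$$
In particular $\boxtimes$ is right exact. For a choice of $\log z$, put $\mathcal Y(m,z)n=z^{L_0}(z^{-L_0}m\boxtimes z^{-L_0}n)$. The left unit constraint and the braiding are given by
$$l(v\boxtimes m)=Y(v,1)m,\qquad c(m\boxtimes n)=e^{L_{-1}}\mathcal Y(n,e^{\pi i})m.$$
Fix real numbers $r_1>r_2>r_1-r_2>0$. The series
$$\mathrm{Pr}(m)=\mathcal Y(m_1,r_1)\mathcal Y(m_2,r_2)m_3,\qquad \mathrm{It}(m)=\mathcal Y(\mathcal Y(m_1,r_1-r_2)m_2,r_2)m_3$$
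converge absolutely in each weight, and the associator $\mathcal A$ sends $\mathrm{Pr}(m)$ to $\mathrm{It}(m)$. The homogeneous components of the $m\boxtimes n$, and those of the $\mathrm{Pr}(m)$, span the respective tensor products.

**(P) Propagation of vacua** [KL, Zh]. Let $X\in\mathcal C^\pm$. Restriction to the vectors $e_1\boxtimes e_2$ identifies $\mathrm{Hom}(\Delta^\pm(E_1)\boxtimes\Delta^\pm(E_2),X)$ with $\mathrm{Hom}_{\mathfrak g[t]}(E_1\otimes E_2,\overline X)$. Here $\mathfrak g[t]$ acts on $E_1$ and $E_2$ by evaluation at $1$ and $0$.

**(N) Negative level.** The category $\mathcal C^-$ consists of the finite-length objects of $\mathcal O^-$. It is an abelian ribbon category whose duals are the contragredients. This is due to [KL] in most cases and to [M] for all $\mathfrak g$ and $\kappa$.

It is also a highest weight category, with standard objects $\Delta^-(\lambda)$ and costandard objects their contragredients [KL, S]. So $M$ is $\Delta$-filtered if and only if $\mathrm{Ext}^1(M,\Delta^-(\lambda)')=0$ for all $\lambda$. An object $T$ is *tilting* if $T$ and $T'$ are both $\Delta$-filtered. The indecomposable tilting module $T(\lambda)$ contains $\Delta^-(\lambda)$ with $\Delta$-filtered quotient. We have $T(0)=V^-$ and $T(\lambda)'\cong T(\lambda^*)$, where $\lambda^*=-w_0\lambda$.

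**(S) Semisimplification** [EO]. Consider a full ribbon subcategory, closed under sums and summands, of a Hom-finite abelian ribbon category with simple unit. A morphism $f$ is *negligible* if $\operatorname{tr}(fg)=0$ for all $g$. The negligible morphisms form a tensor ideal, and the quotient by it is semisimple. A morphism between indecomposable objects is non-negligible exactly when it is an isomorphism between objects of nonzero dimension.

**Lemma 1.** Let $W=\Delta^\pm(E_1)\boxtimes\Delta^\pm(E_2)$.

1. The map $E_1\otimes E_2\to Z(W)$, $e_1\otimes e_2\mapsto[e_1\boxtimes e_2]$, is surjective.
2. At level $k^-$, the module $W$ is $\Delta$-filtered.

*Proof.* (1) Let $B$ be the span of the homogeneous components of all $e_1\boxtimes e_2$. It is $\mathfrak g[t]$-stable, so $U(\mathfrak n)B$ is a submodule. By (P) the map $W\to W/U(\mathfrak n)B$ is zero. Hence $B$ surjects onto $Z(W)$.

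The image of $E_1\otimes E_2$ in $Z(W)$ is a $\mathfrak g$-submodule. It is graded, because $L_0$ acts on $Z(W)$ as a multiple of the Casimir operator. So it contains the image of $B$.

(2) Let $0\to\Delta^-(\lambda)'\to X\to W\to0$ be exact. The surjection $X'\to\Delta^-(\lambda)$ has a graded $(\mathfrak g\oplus\mathfrak n)$-linear section. Dually, $X\to W$ has a graded $\mathfrak g[t]$-linear section. Composing it with $E_1\otimes E_2\to\overline W$ and applying (P) gives a morphism $W\to X$ that splits the sequence. Now apply (N). ∎

By rigidity, $\boxtimes$ is exact on $\mathcal C^-$. So the $\Delta$-filtered objects of $\mathcal C^-$ are closed under $\boxtimes$, and the tilting modules form a ribbon subcategory $\mathcal T$.

## 3. Chiral differential operators and duality

Let $G$ be the simply connected group of $\mathfrak g$, and let $K=G[[t]]$. The action of $\mathfrak g[t]$ on an object of $\mathcal O^\pm$ integrates to a rational action of $K$.

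The chiral differential operators on $G$ form a $\mathbb Z_{\ge0}$-graded vertex algebra $D$ with the following properties [AG, GMS, Z].

* $D$ contains the commutative vertex algebra $\mathbb C[K]$, graded by loop rotation, and $D_0=\mathbb C[G]$.
* There are commuting graded homomorphisms $V^+\to D\leftarrow V^-$. The two copies of $\mathfrak g[t]$ act on $\mathbb C[K]$ by left and right translation.
* For either sign, $D$ is induced from $\mathbb C[K]$, so $D=U(\mathfrak n^\pm)\otimes\mathbb C[K]$.

Superscripts $\pm$ indicate which of the two actions is meant. By the last property, $D$ is a direct sum of copies of $\mathbb C[K]$ under either action of $K$. Hence $D$ lies in $\mathcal O^\pm$ and is an injective rational $K$-module.

Let $D^\alpha$ be the generalized $\alpha$-eigenspace of $L_0^+$. Let $D_{\alpha,\beta}\subset D^\alpha$ be the generalized $\beta$-eigenspace of $L_0^-$.

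**Lemma 2.**

1. The translation operator $\partial$ and the grading operator $H$ of $D$ are $L_{-1}^++L_{-1}^-$ and $L_0^++L_0^-$.
2. Each $D^\alpha$ belongs to $\mathcal C^-$.

*Proof.* (1) Put $L_n=L_n^++L_n^-$. The left and right Casimir operators agree on $\mathbb C[G]$, and the shifted levels are opposite. So $L_0=0$ on $\mathbb C[G]$. Hence $L_0=H$ on $U(\mathfrak n^+)\mathbb C[G]$, which is the space of $t\mathfrak g[t]^-$-invariants of $D$.

The derivation $\delta=\partial-L_{-1}$ commutes with both affine algebras. For $f\in\mathbb C[G]$, the vector $\delta f$ is therefore a $t\mathfrak g[t]^-$-invariant of degree $1$ killed by $L_0$. So $\delta f=0$. Since $\mathbb C[G]$ and the currents generate the vertex algebra $D$, we get $\delta=0$. The equality $L_0=H$ holds on these generators, and the commutator formula now extends it to $D$.

(2) Only the finitely many $\Delta^+(\lambda)$ with $h_\lambda\le\alpha$ can have vectors of weight $\alpha$. So only finitely many $\mathfrak g^+$-types occur in $D^\alpha$. Each $D_n$ is a finite sum of copies of $\mathbb C[G]$ as a $\mathfrak g^+$-module, so its isotypic components are finite-dimensional. By (1), $D_{\alpha,\beta}=D^\alpha\cap D_{\alpha+\beta}$. This space is therefore finite-dimensional, and it is zero unless $\alpha+\beta\in\mathbb Z_{\ge0}$.

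Every nonzero $V^-$-subquotient of $D^\alpha$ receives a nonzero map from a Weyl module. It thus has a nonzero vector of some weight $-h_\lambda\le0$. So the length of $D^\alpha$ is at most $\sum_{\beta\le0}\dim D_{\alpha,\beta}<\infty$. ∎

For $M\in\mathcal C^-$ define
$$F(M)=\mathrm{Hom}_{V^-}(M,D).$$
Evaluation on generators embeds $F(M)$ in a finite sum of copies of $D$. Hence $F(M)\in\mathcal O^+$, and $F(M)_{[\alpha]}=\mathrm{Hom}_{V^-}(M,D^\alpha)$.

**Proposition 3.** We have $F(\Delta^-(E))\cong\Delta^+(E^*)$. On $\Delta$-filtered modules, the contravariant functor $F$ is exact and fully faithful.

*Proof.* Frobenius reciprocity gives
$$F(\Delta^-(E))=U(\mathfrak n^+)\otimes\mathrm{Hom}_K(E,\mathbb C[K])=\Delta^+(E^*).$$
Here $\xi\in E^*$ corresponds to the morphism $f_\xi$ that sends $e\in E$ to the function $g\mapsto\xi(ge)$ in $\mathbb C[G]$.

Since $D$ is $K$-injective, Frobenius reciprocity also gives $\mathrm{Ext}^1_{\mathcal O^-}(\Delta^-(E),D)=0$. So $F$ is exact on $\Delta$-filtered modules and sends them to $\Delta$-filtered modules.

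The same statements hold for $\tilde F=\mathrm{Hom}_{V^+}(-,D)$. For a Weyl module $M$, the evaluation map $M\to\tilde FF(M)$ is the identity on tops, hence an isomorphism. By the five lemma it is an isomorphism for all $\Delta$-filtered $M$. Therefore
$$\mathrm{Hom}(M,N)=\mathrm{Hom}(M,\tilde FFN)=\mathrm{Hom}(FN,FM).\qquad∎$$

## 4. The duality is monoidal

In this section $M$, $N$ and $M_i$ are $\Delta$-filtered objects of $\mathcal C^-$. Put $\overline D=\prod_{\alpha,\beta}D_{\alpha,\beta}$. For $\Phi\in\overline{F(M)}$ and $w\in\overline M$, let $\Phi(w)\in\overline D$ be the element with components $\Phi_\alpha(w_\beta)$.

**Lemma 4.** There is a natural morphism $J_{M,N}:FM\boxtimes FN\to F(M\boxtimes N)$ such that
$$\big(J\,\mathcal Y(f,z)g\big)\big(\mathcal Y(m,z)n\big)=Y_D(f(m),z)\,g(n)\tag{1}$$
for all $f\in FM$, $g\in FN$, $m\in M$, $n\in N$, all $z\ne0$ and every choice of $\log z$.

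*Proof.* Fix $f$, $g$ and $\alpha$. The projection $\pi_\alpha:D\to D^\alpha$ commutes with $V^-$. By the Jacobi identity of $D$, the map
$$m\otimes n\mapsto\pi_\alpha Y_D(f(m),1)g(n)$$
is a $P(1)$-intertwining map of $V^-$-modules. Since $D^\alpha\in\mathcal C^-$, it comes from a unique morphism $I_\alpha(f,g):M\boxtimes N\to D^\alpha$. Together these morphisms define
$$I:FM\otimes FN\to\overline{F(M\boxtimes N)},\qquad I(f,g)(m\boxtimes n)=Y_D(f(m),1)g(n).$$

We claim that $I$ is a $P(1)$-intertwining map of $V^+$-modules. Weights are bounded below, so each coefficient of the required Jacobi identity, projected to weight $\alpha$, is a finite linear relation in $\mathrm{Hom}(M\boxtimes N,D^\alpha)$. It suffices to test this relation on the vectors $m\boxtimes n$. There it is the Jacobi identity of $D$ for a vector of $V^+$ and the vectors $f(m)$, $g(n)$.

By Lemma 1 and Proposition 3, $F(M\boxtimes N)\in\mathcal C^+$. So $I$ induces a morphism $J$ satisfying (1) for $\log z=0$. This property determines $J$, which gives naturality. The general case of (1) follows by conjugating with $z^H=z^{L_0^+}z^{L_0^-}$. ∎

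**Lemma 5.** The morphisms $J$ are compatible with the associativity and unit constraints. Moreover,
$$J_{M,N}=F(c_{M,N})\circ J_{N,M}\circ c_{FM,FN},\qquad \theta_{FM}=F(\theta_M)^{-1}.\tag{2}$$

*Proof.* *Associativity.* Take $f_i\in FM_i$ and $m_i\in M_i$, and put $d_i=f_i(m_i)$. Let $J'=J\circ(1\boxtimes J)$ and $J''=J\circ(J\boxtimes1)$. We claim that
$$(J'\,\mathrm{Pr}(f))(\mathrm{Pr}(m))=Y_D(d_1,r_1)Y_D(d_2,r_2)d_3,$$
$$(J''\,\mathrm{It}(f))(\mathrm{It}(m))=Y_D(Y_D(d_1,r_1-r_2)d_2,r_2)d_3 .$$

Consider the $(\alpha,\beta)$-component of the first left side. It is a bilinear map of finite-dimensional spaces applied to two absolutely convergent series. It is therefore an absolutely convergent double series, indexed by the intermediate weights $\alpha'$ and $\beta'$. Applying (1) twice shows that its $(\alpha',\beta')$-term is the $(\alpha,\beta)$-component of
$$Y_D(d_1,r_1)\,\pi_{\alpha',\beta'}\,Y_D(d_2,r_2)d_3,$$
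where $\pi_{\alpha',\beta'}$ is the projection to $D_{\alpha',\beta'}$. Grouping the terms by the degree $\alpha'+\beta'$ gives the right side. The second formula is proved in the same way.

The two right sides are equal, by associativity in $D$. Hence
$$(J'\,\mathrm{Pr}(f))(\mathrm{Pr}(m))=(J''\mathcal A\,\mathrm{Pr}(f))(\mathcal A\,\mathrm{Pr}(m)).$$
By the spanning property in (T), $J'=F(\mathcal A)\circ J''\circ\mathcal A$. This is the required compatibility.

*Braiding and twist.* Skew-symmetry in $D$, Lemma 2(1) and equation (1) give
$$Y_D(f(m),1)g(n)=e^{L_{-1}^++L_{-1}^-}\,Y_D(g(n),-1)f(m)=\big(J\,c(f\boxtimes g)\big)\big(c(m\boxtimes n)\big).$$
This is the first identity in (2). The second follows from $e^{2\pi iH}=1$.

*Units.* Identify $F(V^-)$ with $V^+$ by $f\mapsto f(\mathbf 1)$. Then (1) gives $J(v\boxtimes g)(\mathbf 1\boxtimes n)=(Y(v,1)g)(n)$, that is, $J_{V^-,N}=F(l)\circ l$. The right unit constraint is $l\circ c$, so its compatibility follows from (2). ∎

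**Proposition 6.** Each $J_{M,N}$ is an isomorphism.

*Proof.* First let $M=\Delta^-(E_1)$ and $N=\Delta^-(E_2)$, and put $W=M\boxtimes N$. Let $\varepsilon:D\to\mathbb C$ be the projection to $D_0=\mathbb C[G]$ followed by evaluation at $1\in G$. It kills $\mathfrak n^+D$ and $\mathfrak n^-D$. So $(\Phi,w)\mapsto\varepsilon(\Phi(w))$ induces a map $Z(FW)\to Z(W)^*$. Consider the composite
$$E_1^*\otimes E_2^*\twoheadrightarrow Z(FM\boxtimes FN)\xrightarrow{Z(J)}Z(FW)\to Z(W)^*\hookrightarrow(E_1\otimes E_2)^*,$$
whose outer maps come from Lemma 1(1). By (1), it sends $\xi_1\otimes\xi_2$ to the functional
$$e_1\otimes e_2\mapsto\varepsilon\big(Y_D(f_{\xi_1}(e_1),1)f_{\xi_2}(e_2)\big)=\xi_1(e_1)\,\xi_2(e_2).$$
The last equality holds because the degree $0$ part of this vertex product is the ordinary product of functions on $G$.

So the composite is bijective. It follows that both outer maps are bijective and that $Z(J)$ is injective. Since $W$ is $\Delta$-filtered, Proposition 3 gives $\dim Z(FW)=\dim Z(W)$. Hence $Z(J)$ is bijective.

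By the graded Nakayama lemma, $J$ is surjective. It splits over $U(\mathfrak n)$, because $FW$ is free. Thus $Z(\ker J)=0$, and so $\ker J=0$.

For general $M$ and $N$ we induct on the lengths of the filtrations. Let $0\to M_1\to M\to M_2\to0$ be an exact sequence of $\Delta$-filtered modules. Then $J$ maps the exact sequence
$$FM_2\boxtimes FN\to FM\boxtimes FN\to FM_1\boxtimes FN\to0$$
to the exact sequence
$$0\to F(M_2\boxtimes N)\to F(M\boxtimes N)\to F(M_1\boxtimes N)\to0 .$$
If the two outer maps are isomorphisms, so is the middle one. The second variable is treated in the same way. ∎

## 5. Proofs of Theorems A and B

**Proof of Theorem A.** Duality is a ribbon equivalence from $\mathcal T$ to its opposite category. By Proposition 3, Lemma 5 and Proposition 6, the functor $T\mapsto F(T')$ is therefore a fully faithful braided monoidal functor $\mathcal T^{\rm rev}\to\mathcal C^+$ that preserves twists. Let $\mathcal P$ be its essential image. We must show that $\mathcal P$ consists exactly of the projective objects.

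Let $X\in\mathcal O^+$. Its weights are nonnegative, and $h_\lambda>0$ for $\lambda\ne0$. Hence $X_{[0]}$ is killed by $\mathfrak g[t]$, and $\mathrm{Hom}(V^+,X)=X_{[0]}$. So $V^+$ is projective.

Every $P\in\mathcal P$ has a dual $P^*$, since monoidal functors preserve duals. Thus
$$\mathrm{Hom}(P,-)=\mathrm{Hom}(V^+,P^*\boxtimes-)$$
preserves surjections in $\mathcal C^+$. As $P$ is finitely generated, it is also projective in $\mathcal O^+$.

The module $P(\lambda)=F(T(\lambda^*))$ surjects onto $F(\Delta^-(\lambda^*))=\Delta^+(\lambda)$. It is finitely generated and projective, with local endomorphism ring. So it has a unique maximal submodule and is the projective cover of $L_k(\lambda)$.

Every nonzero object of $\mathcal O^+$ receives a nonzero map from a Weyl module. By projectivity,

$(*)$ every object of $\mathcal O^+$ is a sum of images of modules $P(\lambda)$.

So a projective object of $\mathcal C^+$ is a summand of a finite sum of modules $P(\lambda)$, and it lies in $\mathcal P$. ∎

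Let $I$ be the maximal ideal of $V^+$, which is also its unique maximal submodule. For a module $M$, let $IM$ be the span of the vectors $v_{(n)}m$ with $v\in I$ and $m\in M$. Put $R(M)=M/IM$. This is the largest quotient of $M$ that is an $L_k(\mathfrak g)$-module.

For a morphism $\varphi:P\to V^+$ in $\mathcal P$ and $M\in\mathcal C^+$, put
$$\varphi_M=l\circ(\varphi\boxtimes1):P\boxtimes M\to M.$$
Since $\mathrm{End}(V^+)=\mathbb C$ and $V^+$ is projective, $\varphi$ is negligible exactly when it is not surjective, that is, when its image lies in $I$. By $(*)$ and the formula for $l$,
$$IM=\sum_{\varphi\text{ negligible}}\operatorname{im}\varphi_M.\tag{3}$$

**Lemma 7.** For $Q\in\mathcal P$, the submodule $IQ$ is the sum of the images of all negligible morphisms $P\to Q$ in $\mathcal P$.

*Proof.* If $\varphi$ is negligible, then so is $\varphi_Q$. By (3) this gives one inclusion.

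Conversely, let $f:P\to Q$ be negligible. Then $\varphi=\mathrm{ev}\circ(f\boxtimes1):P\boxtimes Q^*\to V^+$ is negligible. The zigzag identity gives $f=\varphi_Q\circ(1_P\boxtimes\mathrm{coev})$. So $\operatorname{im}f\subset IQ$. ∎

**Proof of Theorem B.** If $\dim T(\lambda)=0$, then the identity of $P(\lambda)$ is negligible. Otherwise, by (S), a morphism $P(\mu)\to P(\lambda)$ is negligible exactly when it is not surjective. By Lemma 7 and $(*)$,
$$R(P(\lambda))=\begin{cases}L_k(\lambda)&\text{if }\dim T(\lambda)\ne0,\\0&\text{if }\dim T(\lambda)=0.\end{cases}$$
By $(*)$, every $L_k(\mathfrak g)$-module in $\mathcal O^+$ is a sum of images of the $R(P(\lambda))$. This proves the classification and complete reducibility. It also shows that $\mathrm{KL}_k(\mathfrak g)$ is the category of $L_k(\mathfrak g)$-modules in $\mathcal C^+$.

By Lemma 7, $R$ kills negligible morphisms. It therefore induces a functor $\overline{\mathcal P}\to\mathrm{KL}_k(\mathfrak g)$ between semisimple categories. This functor is bijective on isomorphism classes of simple objects, so it is an equivalence.

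It remains to check that $R$ is a ribbon functor. By associativity and braiding, the maps $\varphi_{M\boxtimes N}$, $\varphi_M\boxtimes1$ and $1\boxtimes\varphi_N$ have the same image. By (3), $I(M\boxtimes N)$ is therefore spanned by the components of the $m\boxtimes n$ with $m\in IM$. It is also spanned by those with $n\in IN$. The universal property of $\boxtimes$ now gives
$$R(M\boxtimes N)\cong RM\boxtimes RN.$$

In particular, $\mathrm{KL}_k(\mathfrak g)$ is closed under $\boxtimes$. Intertwining maps among its objects are the same over $V^+$ and over $L_k(\mathfrak g)$. So this is its vertex tensor product, with unit $R(V^+)$ and with constraints given by the formulas in (T). Those formulas commute with the surjections $M\to RM$. Hence $R$ is braided monoidal and preserves twists. Composing with Theorem A finishes the proof. ∎

## 6. Proof of Theorem C

By Theorem B and the Kazhdan–Lusztig equivalence, we must find the indecomposable tilting modules of nonzero dimension for $U_\zeta(\mathfrak{sl}_N)$, and their products modulo negligible modules. Here $\zeta^2$ is a primitive $p$-th root of unity.

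If $p=1$, the category is semisimple with the classical fusion rules, which is the assertion. Assume from now on that $p\ge2$.

We work with $U_\zeta(\mathfrak{gl}_N)$ and partitions $\lambda$ with at most $N$ rows. Its indecomposable tilting modules $T(\lambda)$ restrict to those of $U_\zeta(\mathfrak{sl}_N)$, with the same dimensions. Let $\mathcal S$ be the semisimplified tilting category of $U_\zeta(\mathfrak{gl}_N)$. In this section $\lambda'$ is the transposed partition and $\le$ is the dominance order.

Let $\Lambda^r$ be the quantum exterior powers of the vector representation $V$, and put $\Lambda^\gamma=\bigotimes_j\Lambda^{\gamma_j}$. We use the following standard facts [CKaM, B].

* **(W1)** $\Lambda^r$ is tilting, of dimension ${N\brack r}$. The module $\Lambda^{\lambda'}$ is the direct sum of $T(\lambda)$ and modules $T(\nu)$ with $\nu<\lambda$.
* **(W2)** There are associative merges $\Lambda^r\otimes\Lambda^s\to\Lambda^{r+s}$ and coassociative splits $\Lambda^{r+s}\to\Lambda^r\otimes\Lambda^s$. A split followed by the corresponding merge is the scalar ${r+s\brack r}$.
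* **(W3)** $\mathrm{Hom}(\Lambda^\gamma,\Lambda^\delta)$ is spanned by maps indexed by nonnegative integer matrices $(n_{ij})$ with column sums $\gamma$ and row sums $\delta$. Such a map splits each $\Lambda^{\gamma_j}$ into the $\Lambda^{n_{ij}}$, reorders these by a reduced braid, and merges them into the $\Lambda^{\delta_i}$.

We also use the quantum Lucas theorem. For $0\le n_0,r_0<p$, it shows that ${n_1p+n_0\brack r_1p+r_0}\neq0$ exactly when $r_1\le n_1$ and $r_0\le n_0$. For $W=\Lambda^p$ it gives
$$\dim W=\pm a,\qquad\dim\Lambda^{2p}=\tbinom a2 .$$

**Step 1: only braids survive.** Let $0<j<p$. By (W3), the split and the merge span the two Hom spaces between $W$ and $\Lambda^j\otimes\Lambda^{p-j}$. Their composite on $W$ is ${p\brack j}=0$. So both are negligible.

Now apply (W3) to
$$\mathrm{Hom}_{\mathcal S}(W^{\otimes s}\otimes V^{\otimes r},\;W^{\otimes s'}\otimes V^{\otimes r'}).$$
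Only matrices with exactly one nonzero entry in each row and column can contribute. So this space is zero unless $(s,r)=(s',r')$. In that case it is spanned by tensor products of a braid on $W^{\otimes s}$ and a braid on $V^{\otimes r}$.

**Step 2: the powers of $W$.** If $a=0$, then $W=0$. Let $a\ge1$, and let $c$ be the braiding of $W\otimes W$ in $\mathcal S$.

By Step 1, $1$ and $c$ span $\mathrm{End}_{\mathcal S}(W\otimes W)$. So either $W\otimes W$ is simple, or it is a sum of two simple objects on which $c$ has eigenvalues $u\ne v$. In the second case let $A,B\neq0$ be their dimensions. Since $\operatorname{tr}(c^{\pm1})=\theta_W^{\pm1}\dim W$, we have
$$A+B=a^2,\qquad (Au+Bv)(Au^{-1}+Bv^{-1})=a^2 .$$

* If $a=1$, these equations force $u=v$. So the second case cannot occur, and $c$ is a scalar $u$.
* If $a\ge2$, then $\Lambda^{2p}$ is a summand by (W2). It is nonzero and proper, because its dimension is $\binom a2$. Take $B=\binom a2$. Then $A-B=a$, and the equations force $v=-u$.

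In both cases $\sigma=c/u$ is an involution of trace $a$ that acts by $-1$ on $\Lambda^{2p}$. By Step 1 it defines surjections $\mathbb CS_s\to\mathrm{End}_{\mathcal S}(W^{\otimes s})$.

For a partition $y$ of $s$, let $X_y$ be the image of a corresponding primitive idempotent. Each $X_y$ is simple or zero, and the nonzero ones are pairwise non-isomorphic. They multiply by the Littlewood–Richardson rule.

The partial trace of $\sigma$ is the scalar $\tau=a/\dim W=\pm1$. So a permutation with $n$ cycles has trace $\tau^{s-n}(\dim W)^n=\tau^sa^n$. This is $\tau^s$ times its trace on $(\mathbb C^a)^{\otimes s}$. Since simple objects of $\mathcal S$ have nonzero dimension, $X_y\neq0$ exactly when $y$ has at most $a$ rows.

**Step 3: the powers of $V$.** If $b=0$, then $V=0$ in $\mathcal S$. Let $b\ge1$.

The algebra $\mathrm{End}_{\mathcal S}(V^{\otimes r})$ is the quotient of the Hecke algebra by the radical of a Markov trace. That trace is determined by $\dim V=[N]$ and by the partial trace $\zeta^N$ of the braiding. With $\eta=\zeta^{ap}=\pm1$, we have $[N]=\eta[b]$ and $\zeta^N=\eta\zeta^b$. So the trace is $\eta^r$ times the corresponding trace for $U_\zeta(\mathfrak{gl}_b)$.

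The quotient algebras are therefore the same for $\mathfrak{gl}_N$ and $\mathfrak{gl}_b$, compatibly with tensor products. As $b<p$, the classical description [GW, APa] applies. The simple summands of the powers of $V$ are objects $Y_\mu$, indexed by partitions with at most $b$ rows and $\mu_1-\mu_b\le p-b$. Their fusion coefficients are the $N_{\mu\nu}^\pi$. For $j\le b$ we have $Y_{(1^j)}=\Lambda^j$, the image of the antisymmetrizer.

**Step 4: all simple objects.** The objects $X_y\otimes Y_\mu$, with $y$ and $\mu$ in the above ranges, have nonzero dimension. By Step 1 they are simple and pairwise non-isomorphic. They multiply as in Theorem C.

Let $i\le a$. By (W2), $\Lambda^{ip}$ is a summand of $W^{\otimes i}$, and it is nonzero in $\mathcal S$. By coassociativity, every simple transposition acts on it by $-1$. Hence $\Lambda^{ip}\cong X_{(1^i)}$.

For $0\le j<p$, (W2) also shows that $\Lambda^{ip+j}$ is a summand of $\Lambda^{ip}\otimes\Lambda^j$. By (W1) and the Lucas theorem, in $\mathcal S$ we get
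$$\Lambda^{ip+j}\cong\begin{cases}X_{(1^i)}\otimes Y_{(1^j)}&\text{if }i\le a\text{ and }j\le b,\\0&\text{otherwise.}\end{cases}\tag{4}$$
By (W1), every $T(\lambda)$ of nonzero dimension is therefore isomorphic in $\mathcal S$ to some $X_y\otimes Y_\mu$.

**Step 5: highest weights.** Let $\lambda=\lambda(y,\mu)$, so that $\lambda'=py'+\mu'$. By (4), $X_y\otimes Y_\mu$ is a summand of $\Lambda^{\lambda'}$. Hence it is isomorphic to $T(\xi)$ for some $\xi\le\lambda$.

Write $\xi'_n=pi_n+j_n$ with $0\le j_n<p$. Since $T(\xi)$ occurs in $\Lambda^{\xi'}$, (4) shows that $X_y$ occurs in $\bigotimes_nX_{(1^{i_n})}$ and that $Y_\mu$ occurs in $\bigotimes_nY_{(1^{j_n})}$. By (W1) for $GL_a$ and for $U_\zeta(\mathfrak{gl}_b)$, we have for every $d$
$$\sum_{n\le d}i_n\le\sum_{n\le d}y'_n,\qquad\sum_{n\le d}j_n\le\sum_{n\le d}\mu'_n .$$
So $\xi'\le\lambda'$, that is, $\xi\ge\lambda$. Therefore $X_y\otimes Y_\mu\cong T(\lambda(y,\mu))$.

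Finally, $\lambda(y,\mu)$ determines $(y,\mu)$. Indeed, divide the multiplicity of an entry by $p$. Because $b<p$, the quotient and the remainder are its multiplicities in $y$ and in $\mu$. Restriction to $\mathfrak{sl}_N$ identifies exactly those weights that differ by a multiple of $(1,\dots,1)$. This proves Theorem C. ∎
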